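\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newcommand{\A}{\mathcal A}\newcommand{\W}{\mathcal W}\newcommand{\Hk}{\mathcal H}
\newcommand{\F}{\mathbb F}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\M}{\mathbb M}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\ot}{\otimes}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\les}{\lesssim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[A H\"ormander-Mikhlin theorem in infinitely many letters]{Free products of maps on noncommutative $L_p$-spaces and a H\"ormander-Mikhlin theorem in infinitely many letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

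\begin{abstract}
We study maps on a tracial free product that act on every letter of a reduced word. We show that a free product of unital $*$-preserving orthogonal projections is completely bounded on $L_p$ for all $1<p<\infty$ when the projections satisfy an $L_\infty$--$L_2$ inequality. This inequality is necessary once the factors may be enlarged and repeated, and uniform $L_p$-bounds on the factors cannot replace it. The projections may be perturbed by completely bounded maps that are strict contractions on their kernels. It follows that if $m:\Z\to\C$ satisfies a H\"ormander-Mikhlin condition and a Stolz condition, then $g_{i_1}^{k_1}\cdots g_{i_n}^{k_n}\mapsto m(k_1)\cdots m(k_n)$ is a completely bounded $L_p$-multiplier on the free group, with no restriction on $n$. We also obtain the $L_p$-convergence of the cubical partial sums of Fourier series on free groups.
\end{abstract}

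\maketitle

\section{Introduction}

The H\"ormander-Mikhlin theorem deteriorates with the dimension. If $m$ is an $L_p$-multiplier on $\Z$ of norm $C$, then $m(k_1)\cdots m(k_d)$ has norm $C^d$ on $\Z^d$, so an infinite product can be bounded only when $C\le1$. The purpose of this article is to show that this obstruction disappears for a large class of symbols when the variables are free.

Free products of unital completely positive trace preserving maps are again completely positive \cite{BD01}. The Poisson semigroup of Haagerup \cite{Ha79} is the basic example. Without positivity, Ricard and Xu \cite{RX06} estimated free products of completely bounded maps on words of a fixed length, and Junge, Parcet and Xu \cite{JPX07} proved Khintchine inequalities in $L_p$ for such words. Singular operators entered with the free Hilbert transforms of Mei and Ricard \cite{MR17}, which act on the first letter; see \cite{GPX22} for extensions to groups acting on trees. Mei, Ricard and Xu \cite{MRX} then proved that arbitrary completely bounded maps can be applied to the first $d$ letters, and deduced a H\"ormander-Mikhlin theorem for symbols $m(k_1,\cdots,k_d)$ on free groups. Their constants depend on $d$.

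For singular symbols involving all the letters, the known results are mainly negative. The projections onto the balls of the word length $|\cdot|$ are not uniformly bounded for $p>3$ \cite{BF06}. For $1<q<\infty$, the projections onto the balls of $(\sum_l|k_l|^q)^{1/q}$ are not uniformly completely bounded for any $p\ne2$ \cite{GLP26}. The symbol $z^{|g|}$ with $z\in\T\setminus\{\pm1\}$ is a completely bounded Schur multiplier but an unbounded Fourier multiplier for $p\neq2$ \cite{GPPW26}, so positive results cannot be imported from Schatten classes.

\medskip

Let $\F_\infty$ be the free group on $g_1,g_2,\cdots$, let $\lambda$ be its left regular representation and $\wh\F_\infty$ its von Neumann algebra. We write $g=g_{i_1}^{k_1}\cdots g_{i_n}^{k_n}$ in reduced form, that is, with $i_1\ne i_2\ne\cdots\ne i_n$ and $k_l\ne0$.

\begin{thm}\label{main1}
Let $K\ge1$ and let $m_i:\Z\to\C$, $i\ge1$, satisfy
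\begin{align}
k^2\,|m_i(k+1)-2m_i(k)+m_i(k-1)|&\le K,\qquad |k|\ge2,\label{HM}\\
\max_\pm|1-m_i(\pm k)|&\le K\min_\pm\big(1-|m_i(\pm k)|\big),\qquad k\ge1.\label{St}
\end{align}
Then
$$\lambda(g)\mapsto m_{i_1}(k_1)\,m_{i_2}(k_2)\cdots m_{i_n}(k_n)\,\lambda(g)$$
extends to a completely bounded map on $L_p(\wh\F_\infty)$ for all $1<p<\infty$, with cb-norm controlled by $p$ and $K$ only.
\end{thm}

The Stolz condition \eqref{St} is automatic for even symbols with values in $[0,1]$. It cannot be weakened to $|m_i|\le1$. Indeed, if $m_i\equiv z\in\T$, the symbol restricts to $z^{2|h|}$ on the subgroup freely generated by $g_1g_2$ and $g_3g_4$, and \cite{GPPW26} applies when $z^4\neq1$.

\begin{corollary}\label{cubes}
Let $1<p<\infty$.
\begin{enumerate}[\rm i)]
\item For arbitrary $N_i\in[0,\infty]$, the projection onto the words with $|k_l|\le N_{i_l}$ for all $l$ has cb-norm at most $C_p$ on $L_p(\wh\F_\infty)$. In particular, the Fourier series of any $x\in L_p(\wh\F_\infty)$, summed over the cubes $\{\max_l|k_l|\le N\}$, converges to $x$ in norm.
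\item For $0<q<\infty$ and $\varphi<\pi/2$, the multipliers $\exp(-\zeta\sum_l|k_l|^q)$ with $|\arg\zeta|\le\varphi$ are uniformly completely bounded on $L_p(\wh\F_\infty)$.
\end{enumerate}
\end{corollary}

Thus the result of \cite{GLP26} is reversed at $q=\infty$. For $q>2$ the semigroup in ii) is not positive.

\medskip

These statements come from a theorem on von Neumann algebras. Let $(\A,\tau)=*_{i\in I}(\A_i,\tau_i)$ be a free product of finite von Neumann algebras with faithful normal tracial states. If the maps $T_i$ are unital and preserve centered elements, their free product is defined on reduced words by
$$(*_iT_i)(a_1\cdots a_n)=T_{i_1}(a_1)\cdots T_{i_n}(a_n).$$
A \emph{real projection} is an orthogonal projection $P_i$ on $L_2(\A_i)$ with $P_i1=1$ and $P_i(a^*)=P_i(a)^*$. We put $Q_i={\rm Id}-P_i$ and consider the following endpoint condition.
\begin{itemize}
\item[{\bf(E)}] For every $2<p<\infty$ there is $c_p$ such that, for all $i$, $n$ and $u\in\M_n(\A_i)$,
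$$\|({\rm Id}\ot Q_i)u\|_p\le c_p\,\|u\|_\infty^{1-2/p}\,\|({\rm Id}\ot Q_i)u\|_2^{2/p}.$$
\end{itemize}
It holds for conditional expectations, and for Calder\'on-Zygmund operators because they map $L_\infty$ to BMO.

\begin{thm}\label{main2}
Let $(P_i)$ be real projections satisfying {\bf(E)}. Let $S_i=Q_iS_iQ_i$ be maps such that
$$\sup_i\|S_i\|_{B(L_2(\A_i))}<1\quad\text{and}\quad\sup_i\|S_i\|_{{\rm cb}(L_p(\A_i))}<\infty\ \text{ for all }1<p<\infty.$$
Then $*_i(P_i+S_i)$ extends to a completely bounded map on $L_p(\A)$ for all $1<p<\infty$. In particular, so does $*_iP_i$.
\end{thm}

The cb-norm depends only on $p$ and on the constants in the hypotheses. For finitely many letters, \cite{MRX} needs only bounds on $L_p$ and $L_2$. For infinitely many letters an endpoint condition is unavoidable, and {\bf(E)} is the right one. To state this, let $\wt\A_i=\A_i\ot\C^2$ with the uniform state on $\C^2$, let $\E_i:\wt\A_i\to\A_i$ be the conditional expectation, and put $\wt P_i={\rm Id}-Q_i\E_i$. This projection removes the same subspace as $P_i$. Let $\wt P$ be the free product of countably many copies of each $\wt P_i$.

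\begin{thm}\label{main3}
$\wt P$ is completely bounded on $L_p$ for all $1<p<\infty$ if and only if $(P_i)$ satisfies {\bf(E)}. Moreover, there are real projections, uniformly completely bounded on each $L_p$, $1<p<\infty$, whose free product is completely bounded only for $p=2$.
\end{thm}

The main new tool is Theorem~\ref{cut}: an operator that removes initial segments of words is bounded on $L_p$, $p\ge2$, as soon as it is bounded on $L_2$. It allows us to cut a word at a place that depends on the word. From earlier work we take the passage from $p$ to $2p$ through Cotlar type identities, brought to free products in \cite{MR17}, and the length reduction formula of \cite{JPX07,MRX}. The identity behind Theorem~\ref{cut} is close in spirit to Dabrowski's estimate \cite{Da10} for partial traces of free difference quotients.

Two limitations should be noted. Theorem~\ref{main1} does not cover one-sided symbols such as $1_{k>0}$. The cubes are infinite sets, so we do not decide whether some ordering of $\lambda(\F_\infty)$ is a Schauder basis of $L_p$.

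\medskip

Section~\ref{prel} fixes the notation and section~\ref{cutting} treats the cutting operators. Theorem~\ref{main2} is proved in section~\ref{core}, and its applications to free groups in section~\ref{groups}. The appendix contains the proof of Theorem~\ref{main3}. Constants implicit in $\les$ and $\simeq$ depend only on the exponents and on the constants in the hypotheses.

\section{Preliminaries}\label{prel}

We refer to \cite{PX03} for noncommutative $L_p$-spaces and their interpolation. A \emph{letter of index $i$} is a centered element of $\bigcap_{p<\infty}L_p(\A_i)$. A \emph{word} is a product $x=a_1\cdots a_n$ of letters in which neighbours have different indices. Its length is $\ell(x)=n$, and $1$ is the empty word. We put $x_{\le k}=a_1\cdots a_k$ and $x_{>k}=a_{k+1}\cdots a_n$. The span $\W$ of the words is a $*$-algebra, dense in $L_p(\A)$ for $p<\infty$. A \emph{polynomial} is an element of $\W$ with matrix coefficients of arbitrary size. All maps act trivially on the coefficients, which we omit from formulas. Thus estimates for polynomials are cb-estimates.

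For words $x=a_1\cdots a_n$ and $y=b_1\cdots b_m$ we have
\begin{equation}\label{prod}
xy^*=\sum_{r=0}^{n\wedge m}\gamma_r\,\omega_r,\qquad\gamma_r=\prod_{l=0}^{r-1}\tau(a_{n-l}b_{m-l}^*).
\end{equation}
Here $\omega_r$ is the concatenation of $x_{\le n-r}$ and $(y_{\le m-r})^*$, except that if the two letters that meet have the same index, they are \emph{merged} into their centered product. We say that $r$ letters of each word are \emph{cancelled} in this term.

Let $H=L_2(\A)$. We write $|u\ra$ for $u\in H$ viewed as a column, and $\la v|=|v^*\ra^*$, which is a row depending linearly on $v$. Norms of expressions such as $\sum|u\ra w\la v|$ are taken in $L_p(B(H)\overline\ot\A)$. Columns and rows can themselves serve as matrix coefficients.

We use the following two results for $2\le p<\infty$. If $z=\sum_iz_i=\sum_\alpha a_\alpha$ is a polynomial of length one and $z_i$ is its part of index $i$, then by \cite{JPX07} (see also \cite[Remark 4.7]{MRX})
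\begin{equation}\label{Kh}
\|z\|_p\simeq\Big(\sum_i\|z_i\|_p^p\Big)^{1/p}+\Big\|\sum_\alpha|a_\alpha\ra\Big\|_p+\Big\|\sum_\alpha\la a_\alpha|\Big\|_p.
\end{equation}
If each $a_\alpha v_\alpha$ is a word with first letter $a_\alpha$, then \cite[Theorem 4.6]{MRX} reads
\begin{equation}\label{red}
\Big\|\sum_\alpha a_\alpha v_\alpha\Big\|_p\simeq\Big\|\sum_\alpha|a_\alpha\ra v_\alpha\Big\|_p+\Big\|\sum_\alpha a_\alpha\la v_\alpha|\Big\|_p.
\end{equation}
Taking adjoints gives the analogue for the last letter. Both results are stated there for bounded letters and extend to ours by approximation.

Let $t$ be a Haar unitary free from $\A$. For arbitrary $u_\alpha,v_\alpha\in\W$,
\begin{equation}\label{mark}
\Big\|\sum_\alpha u_\alpha tv_\alpha\Big\|_p\simeq\Big\|\sum_\alpha|u_\alpha\ra v_\alpha\Big\|_p+\Big\|\sum_\alpha u_\alpha\la v_\alpha|\Big\|_p.
\end{equation}
To see this, multiply on the right by $t^*$, split off the conditional expectation onto $t\A t^*$, and apply \eqref{red} in $\A*t\A t^*$.

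We also need two standard matrices attached to a word $x=a_1\cdots a_n$ (compare \cite{RX06}):
$$\Hk(x)=\sum_{k=0}^n|x_{\le k}\ra\la x_{>k}|,\qquad\Hk_i(x)=\sum_{k:\ a_k\text{ has index }i}|x_{\le k-1}\ra\,a_k\,\la x_{>k}|.$$
Let $\rho_i$ be the projection of $H$ onto the span of the words whose last letter has index $i$, and let $H_i=\ker\rho_i$. Then $H=H_i\ot L_2(\A_i)$. Left multiplication by $\A$ commutes with the right action of $\A_i$, so it defines a $*$-homomorphism $\pi_i:\A\to B(H_i)\overline\ot\A_i$.

\begin{lemma}\label{hankel}
We have $\Hk(x)=x-\sum_i\rho_ix\rho_i$ and $\Hk_i(x)=({\rm Id}\ot({\rm Id}-\tau))\pi_i(x)$. In particular $\Hk$ extends to $\A$ with cb-norm at most $2$.
\end{lemma}

\begin{proof}
Let $w$ be a word ending with index $i$. In the expansion of $xw$, all terms end with index $i$ except the one in which $w$ is completely cancelled. That term is $\Hk(x)w$. Since also $\Hk(x)1=x$, the first formula follows.

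If $w,w'\in H_i$ are words and $c$ is a letter of index $i$, then $wcw'^*$ is a word. Hence $\tau(w'^*xwc)=\tau(x\,wcw'^*)$ is computed letter by letter, which gives the second formula.
\end{proof}

\section{Cutting reduced words}\label{cutting}

Given a linear map $e:\W\to H$, define on words
$$\nabla_e(x)=\sum_{k=0}^{\ell(x)}|e(x_{\le k})\ra\,x_{>k},\qquad\nabla_e^{\rm op}(x)=\nabla_e(x^*)^*.$$
For polynomials $X,Y$ with column and row coefficients, $X\equiv Y$ means that $X-Y$ involves only the empty word. We start with a Cotlar type formula, valid for every $e$.

\begin{lemma}\label{cotlar}
For $x,y\in\W$,
$$\nabla_e(x)\nabla_e(y)^*\equiv\nabla_e\big(x\nabla_e(y)^*\big)+\nabla_e^{\rm op}\big(\nabla_e(x)y^*\big)-\nabla_e\nabla_e^{\rm op}(xy^*).$$
\end{lemma}

\begin{proof}
Let $\nabla_j(x)=|x_{\le j}\ra x_{>j}$ if $\ell(x)\ge j$, and $\nabla_j(x)=0$ otherwise. It suffices to prove
\begin{equation}\label{cotjk}
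\nabla_j(x)\nabla_k(y)^*\equiv\nabla_j\big(x\nabla_k(y)^*\big)+\nabla_k^{\rm op}\big(\nabla_j(x)y^*\big)-\nabla_j\nabla_k^{\rm op}(xy^*)
\end{equation}
for words $x,y$ and all $j,k\ge0$. One then sums over $j,k$ and applies $e$ to the column and to the row.

Put $\alpha=\ell(x)-j$, $\beta=\ell(y)-k$ and $\Omega_r=\gamma_r\nabla_j\nabla_k^{\rm op}(\omega_r)$, with the notation of \eqref{prod}. If $r\ge\alpha\vee\beta$, then $\ell(\omega_r)\le j+k$, so $\Omega_r\equiv0$. Hence
$$\nabla_j\nabla_k^{\rm op}(xy^*)\equiv\sum_{r<\alpha\vee\beta}\Omega_r.$$
Next expand $x(y_{>k})^*$. The terms with $r<\beta$ contribute $\Omega_r$ to $\nabla_j(x\nabla_k(y)^*)$. The term $r=\beta$ contributes a nonempty word only if $0\le\beta<\alpha$, and then it contributes
$$\Lambda=\gamma_\beta\,|x_{\le j}\ra\,a_{j+1}\cdots a_{\ell(x)-\beta}\,|y_{\le k}\ra^*.$$
Put $\Lambda=0$ in the other cases, and define $\Lambda'$ symmetrically, so that $\Lambda'=0$ unless $0\le\alpha<\beta$. We get
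$$\nabla_j\big(x\nabla_k(y)^*\big)\equiv\sum_{r<\beta}\Omega_r+\Lambda,\qquad\nabla_k^{\rm op}\big(\nabla_j(x)y^*\big)\equiv\sum_{r<\alpha}\Omega_r+\Lambda'.$$
Expanding $x_{>j}(y_{>k})^*$ in the same way gives
$$\nabla_j(x)\nabla_k(y)^*\equiv\sum_{r<\alpha\wedge\beta}\Omega_r+\Lambda+\Lambda'.$$
Now \eqref{cotjk} follows from $1_{r<\alpha\wedge\beta}=1_{r<\alpha}+1_{r<\beta}-1_{r<\alpha\vee\beta}$.
\end{proof}

\begin{thm}\label{cut}
Assume that $\|\nabla_e(x)\|_2\le\|x\|_2$ for all $x\in\W$. Then for $2\le p<\infty$ the map $\nabla_e$ is completely bounded on $L_p(\A)$, with cb-norm majorized by a constant depending only on $p$.
\end{thm}

\begin{proof}
The coefficient of the empty word in $\nabla_e(x)$ is $|e(x)\ra$, so $e$ is a contraction on $H$. We have $\|e\Hk(x)\|_2=\|\nabla_e(x)\|_2\le\|x\|_2$, and $\|e\Hk(x)\|_\infty\le2\|x\|_\infty$ by Lemma~\ref{hankel}. By interpolation,
\begin{equation}\label{eH}
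\|e\Hk(x)\|_p\le2\|x\|_p,\qquad 2\le p\le\infty.
\end{equation}
Suppose that $\nabla_e$, hence also $\nabla_e^{\rm op}$, has cb-norm $K_p$ on $L_p$, and let $x$ be a polynomial. The coefficient of the empty word in $\nabla_e(x)\nabla_e(x)^*$ is $e\Hk(x)(e\Hk(x))^*$. Removing the empty word is an operation of norm at most $2$. So Lemma~\ref{cotlar} and the H\"older inequality yield
$$\|\nabla_e(x)\|_{2p}^2\le4\|x\|_{2p}^2+4K_p\|x\|_{2p}\|\nabla_e(x)\|_{2p}+2K_p^2\|x\|_{2p}^2.$$
Thus $K_{2p}\les1+K_p$. We conclude by starting from $K_2\le1$ and interpolating.
\end{proof}

The theorem can be read as an optional stopping inequality. Let $\mathcal C$ be a set of reduced words in a free product of groups, none of which is an initial segment of another. Let $L_c$ be the projection onto the words that begin with $c$. Taking for $e$ the projection onto the span of $\lambda(\mathcal C)$, we obtain
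$$\Big\|\Big(\sum_{c\in\mathcal C}|L_cx|^2\Big)^{1/2}\Big\|_p\le C_p\|x\|_p,\qquad2\le p<\infty,$$
whatever the lengths of the words in $\mathcal C$.

\section{Free products of maps}\label{core}

Throughout this section $(P_i)$ satisfies {\bf(E)}. We will use the following consequence of real interpolation twice. If a linear map $\Phi$ is bounded on $L_2$ and satisfies
\begin{equation}\label{GN}
\|\Phi x\|_p\les\|x\|_\infty^{1-2/p}\|x\|_2^{2/p}\quad\text{for all }2<p<\infty,
\end{equation}
then it maps $(L_2,L_\infty)_{1-2/p,1}=L_{p,1}$ to $L_p$. By reiteration it is bounded on every $L_p$, $2\le p<\infty$. In particular the $Q_i$ are uniformly completely bounded on these spaces, so they map letters to letters.

Call a letter $a$ \emph{good} if $P_ia=a$ and \emph{bad} if $Q_ia=a$. A word is \emph{pure} if each of its letters is good or bad, and \emph{good} if all of them are good. Pure words span $\W$. Adjoints of good letters are good, and likewise for bad ones. A good letter is orthogonal to a bad one, so \emph{a bad letter can be cancelled only by a bad letter}. In \eqref{prod} we always split a merged letter into its good and bad parts.

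Let $\Pi_n$ be the orthogonal projection onto the span of the pure words with exactly $n$ bad letters. Thus $\Pi_0=*_iP_i$. Let $L$ be the projection onto the words whose first letter is bad.

\subsection{An intermediate result}

Let $j\ge1$. Write a pure word with at least $j$ bad letters as $x=ubv$, where $b$ is its $j$-th bad letter, and put
\begin{gather*}
C_jx=|ub\ra v,\qquad D_jx=|u\ra bv,\qquad\Theta_jx=|u\ra b\la v|,\\
R_jx=u\la bv|,\qquad R_j'x=ub\la v|.
\end{gather*}
These maps are set to zero on pure words with fewer than $j$ bad letters. By \eqref{red} and its adjoint version, for $2\le p<\infty$,
\begin{equation}\label{DCT}
\|D_jx\|_p\simeq\|C_jx\|_p+\|\Theta_jx\|_p,\qquad\|R_j'x\|_p\simeq\|R_jx\|_p+\|\Theta_jx\|_p.
\end{equation}
Counting bad letters from the right gives
\begin{equation}\label{RC}
R_j\Pi_nx=\Pi_{j-1}\big[C_{n-j+1}(x^*)^*\big],\qquad1\le j\le n.
\end{equation}

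\begin{lemma}\label{CDT}
For $2\le p<\infty$ the maps $C_j$, $\Theta_j$, $D_j$ and $L$ are completely bounded on $L_p(\A)$, uniformly in $j$.
\end{lemma}

\begin{proof}
Let $e$ be the projection onto the span of the pure words with exactly $j$ bad letters whose last letter is bad. Then $C_j=\nabla_e$ is a contraction on $L_2$, and Theorem~\ref{cut} applies.

We estimate $\Theta_jx$ by \eqref{Kh}, regarding $|u\ra\la v|$ as a coefficient. The column term has the norm of $\sum|ub\ra\la v|=e\Hk(x)$, which is controlled by \eqref{eH}. The row term has the norm of $\sum|u\ra\la bv|$. This is $\Hk(x)$ multiplied on both sides by projections, and it depends contractively on $x\in L_2$. So it is controlled by the same interpolation.

By Lemma~\ref{hankel}, the part of $\Theta_jx$ of index $i$ is
$$\Theta_{j,i}x=({\rm Id}\ot Q_i)\big(\Pi_{j-1}\pi_i(x)\big),\qquad\text{where }\ \|\Pi_{j-1}\pi_i(x)\|_\infty\le\|x\|_\infty.$$
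Apply {\bf(E)} to the finite corners of $\Pi_{j-1}\pi_i(x)$ and pass to the limit. This gives
$$\sum_i\|\Theta_{j,i}x\|_p^p\le c_p^p\,\|x\|_\infty^{p-2}\sum_i\|\Theta_{j,i}x\|_2^2\le c_p^p\,\|x\|_\infty^{p-2}\|x\|_2^2.$$
So $\Phi=\oplus_i\Theta_{j,i}$ satisfies \eqref{GN} and is bounded on $L_p$. This settles $\Theta_j$. The bound for $D_j$ follows from \eqref{DCT}. Finally $Lx=\la1|D_1x$.
\end{proof}

\subsection{A reduction formula at a bad letter}

A nondecreasing sequence is called \emph{tame} if it is bounded by $\exp(C\log^C(n+3))$ for some $C$. Tameness is preserved by sums, products and the substitution $n\mapsto2n+1$. Moreover, if $f$ is tame, $\kappa(0)<\infty$ and
\begin{equation}\label{halving}
\kappa(n)\le f(n)\big(1+\kappa(\lfloor n/2\rfloor)\big),\qquad n\ge1,
\end{equation}
then $\kappa$ has a tame majorant, since $O(\log n)$ iterations reach $0$.

\begin{prop}\label{tame}
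Let $p\in\{2,4,8,\cdots\}$.
\begin{enumerate}[\rm i)]
\item There is a tame sequence $B_p$ such that, for $1\le j\le n$ and all polynomials $z=\Pi_nz$,
$$\|z\|_p\le B_p(n)\big(\|D_jz\|_p+\|R_jz\|_p\big).$$
\item Let $S_i=Q_iS_iQ_i$ be contractions on $L_2$, uniformly completely bounded on each $L_s$, $2\le s<\infty$, and let $T=*_i(P_i+S_i)$. Then $\|T\Pi_n\|_{{\rm cb}(L_p)}$ has a tame majorant. Taking $S_i=Q_i$, so does $\|\Pi_n\|_{{\rm cb}(L_p)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Both assertions are clear for $p=2$. We assume them for $p$ and prove them for $q=2p$. Let $\kappa_p$ be a tame majorant of $\|\Pi_n\|_{{\rm cb}(L_p)}$.

\smallskip\noindent
{\it Step 1: assertion} i). Put $N=\|D_jz\|_q+\|R_jz\|_q$. By \eqref{DCT}, $\|R_j'z\|_q\les N$. Hence
$$J=R_j'(z)R_j'(z)^*-R_j(z)R_j(z)^*\quad\text{satisfies}\quad\|J\|_p\les N^2.$$
Let $x=ubv$ and $y=u'b'v'$ be pure words with $n$ bad letters, $b$ and $b'$ being the $j$-th ones. Put $\alpha=\ell(v)$ and $\beta=\ell(v')$. We sort the nonzero terms of \eqref{prod}.

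If $r>\alpha$, then $b$ is cancelled against the $(n-j+1)$-th bad letter of $y$ from the right, which is $b'$. So $\alpha=\beta$. The same holds if $r>\beta$. These terms add up to $\tau(bv(b'v')^*)uu'^*=R_j(x)R_j(y)^*$. Similarly, the terms with $r\ge\alpha=\beta$ add up to $R_j'(x)R_j'(y)^*$. So the terms with $r=\alpha=\beta$ add up to the polarization $J(x,y)$ of $J$.

All terms with $r\le\alpha$ also have $r\le\beta$. Let $A(x,y)$ be the sum of those in which the letter following $u$ is bad. This letter is either $b$ or the bad part of a merged letter. The remaining terms have $r=\alpha$ and a good merged letter, and they are of two kinds.
\begin{itemize}
\item If $\alpha=\beta$, they form $\Pi_{2j-2}J(x,y)$.
\item If $\alpha<\beta$, all bad letters of $v'$ have been cancelled, so these terms have exactly $2j-1$ bad letters. Call their sum $E(x,y)$.
\end{itemize}
Now consider $A(y,x)^*$, which is also a sum of terms of $xy^*$. Its terms with $r<\alpha$ have at least $2j$ bad letters. Its terms with $2j-1$ bad letters are therefore those of $E(x,y)$, for which $r=\alpha<\beta$, and those of $\Pi_{2j-1}J(x,y)$, for which $r=\alpha=\beta$. Extending by sesquilinearity and writing $A=A(z,z)$, we obtain
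\begin{equation}\label{zz}
zz^*=A+\Pi_{2j-1}(A^*-J)+\Pi_{2j-2}J+R_j(z)R_j(z)^*.
\end{equation}

It remains to estimate $A=\sum_{m=2j-1}^{2n+1}\Pi_mA$. In each term of $A(x,y)$, the $j$-th bad letter is the one following $u$. The terms of $(bv)y^*$ with $r\le\alpha$ and a bad first letter correspond exactly to those of $A(x,y)$. The only term of $(bv)y^*$ with $r>\alpha$ is a multiple of $u'^*$, which has $j-1$ bad letters. Consequently, for $m\ge2j-1$,
$$D_j\Pi_mA=\Pi_{m-j+1}L\big(D_j(z)z^*\big),\qquad R_j\Pi_mA=\sum u\,\big\la\Pi_{m-j+1}L(bv\,z^*)\big|,$$
where $z=\sum ubv$. By Lemma~\ref{CDT} and the H\"older inequality,
$$\|D_j\Pi_mA\|_p\les\kappa_p(2n+1)\,N\|z\|_q.$$
For the second expression let $z^\sharp=\sum u\,t\,bv$, so that $\|z^\sharp\|_q\simeq N$ by \eqref{mark}. An orthogonal projection acts contractively on rows. Using \eqref{mark} once more,
$$\|R_j\Pi_mA\|_p\le\Big\|\sum u\,\la bv\,z^*|\Big\|_p\les\|z^\sharp z^*\|_p\les N\|z\|_q.$$
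We apply i) at the exponent $p$ to each $\Pi_mA$ and return to \eqref{zz}:
$$\|z\|_q^2\les n\,B_p(2n+1)\,\kappa_p(2n+1)^2\,\big(N\|z\|_q+N^2\big).$$
This proves i) at the exponent $q$.

\smallskip\noindent
{\it Step 2: the projection $\Pi_0$.} Let $x$ be a polynomial, $y=\Pi_0x$ and $w=x-y$. Only a merged letter can be bad in $y^*y$, so
$$y^*y=\Pi_0(y^*y)+\Pi_1(y^*y).$$
We claim that
\begin{align}
\Pi_0(w^*w)&=\Pi_0\big(D_1(x)^*D_1(x)\big),\label{id0}\\
D_1(w^*y)&=L\big(D_1(x^*)y\big).\label{id1}
\end{align}

For \eqref{id0}, take pure words $ubv$ and $u'b'v'$ with first bad letters $b$ and $b'$. Consider a term of $(ubv)^*u'b'v'$ in which $r$ letters are cancelled. It can be good only if $b$ and $b'$ are cancelled or merged, that is, if $r\ge\ell(u)\vee\ell(u')$. If $\ell(u)\ne\ell(u')$, this cancels a bad letter against a good one, and the term vanishes. If $\ell(u)=\ell(u')$, these terms add up to $\tau(u^*u')(bv)^*b'v'$. This proves \eqref{id0}.

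For \eqref{id1}, take $ubv$ as before and a good word $y$. The letter $b$ cannot be cancelled in $(bv)y$, so each term of this product starts with a letter having the index of $b$. If that letter is bad, it is the first bad letter of the corresponding term of $(ubv)y$. If it is good, then $v$ has been cancelled and the whole term is good. This proves \eqref{id1}.

Since $y^*y=y^*x+x^*y-x^*x+w^*w$, the identity \eqref{id0}, Lemma~\ref{CDT} and the boundedness of $\Pi_0$ on $L_p$ give
$$\|\Pi_0(y^*y)\|_p\les\|x\|_q\|y\|_q+\|x\|_q^2.$$
Let $z=\Pi_1(y^*y)$. By \eqref{id1},
$$D_1z=D_1(y^*y)=D_1(x^*y)-L\big(D_1(x^*)y\big),$$
so $\|D_1z\|_p\les\|x\|_q\|y\|_q$. As $z=z^*$, we have $R_1z=(C_1z)^*$, and \eqref{DCT} yields $\|R_1z\|_p\les\|D_1z\|_p$. Assertion i) at the exponent $p$ now gives $\|z\|_p\les\|x\|_q\|y\|_q$. Altogether
$$\|y\|_q^2\les\|x\|_q\|y\|_q+\|x\|_q^2,$$
so $\Pi_0$ is completely bounded on $L_q$.

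\smallskip\noindent
{\it Step 3: assertion} ii). Let $\kappa(n)=\max_{m\le n}\|T\Pi_m\|_{{\rm cb}(L_q)}$. By Step 2, $\kappa(0)<\infty$. Let $1\le m\le n$, $j=\lceil m/2\rceil$ and $z=T\Pi_mx$. The maps $T$ and $\Pi_l$ are contractions on $H$, hence complete contractions on columns and on rows. Up to such maps on the column and row factors:
\begin{itemize}
\item $C_jz$ is the image of $C_jx$ under $T\Pi_{m-j}$;
\item $R_jz$ is the image of $C_{m-j+1}(x^*)^*$ under $T\Pi_{j-1}$, by \eqref{RC};
\item $\Theta_jz$ is obtained from $\Theta_jx$ by applying $S_i$ to the part of index $i$ for each $i$, an operation that is completely bounded by \eqref{Kh}.
\end{itemize}
Both $m-j$ and $j-1$ are at most $n/2$. Step 1, \eqref{DCT} and Lemma~\ref{CDT} give
$$\|z\|_q\les B_q(n)\big(1+\kappa(\lfloor n/2\rfloor)\big)\|x\|_q.$$
Thus $\kappa$ satisfies \eqref{halving}, and the induction is complete.
\end{proof}

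\subsection{Proof of Theorem~\ref{main2}}

Choose $0<r<1$ with $\sup_i\|S_i\|_{B(L_2)}\le r$, and let $T=*_i(P_i+r^{-1}S_i)$. On $\W$ we have
$$*_i(P_i+S_i)=\sum_{n\ge0}r^n\,T\Pi_n.$$
By Proposition~\ref{tame}, this series converges absolutely in cb-norm when $p$ is a power of $2$. Interpolation gives all $2\le p<\infty$. The $L_2$-adjoints of the $S_i$ satisfy the same hypotheses, so the range $1<p<2$ follows by duality. \qed

\section{Multipliers on free groups}\label{groups}

We recall some facts on the circle. Let $\phi:\Z\to\C$ satisfy
\begin{equation}\label{M1}
|\phi(k)|+|k|\,|\phi(k+1)-\phi(k)|\les1.
\end{equation}
The Fourier multiplier $T_\phi$ is completely bounded on $L_p(\T)$ for $1<p<\infty$ \cite{Bou86}. Its kernel satisfies H\"ormander's condition, so it maps $L_\infty(\T;\M_n)$ to the column and row BMO spaces, uniformly in $n$ (see \cite{Me07,JMP14}). Musat's theorem $[{\rm BMO},L_2]_{2/p}=L_p$ \cite{Mu03}, applied to the dyadic filtration, then gives
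\begin{equation}\label{EM}
\|T_\phi u\|_p\les\|u\|_\infty^{1-2/p}\,\|T_\phi u\|_2^{2/p},\qquad u\in L_\infty(\T;\M_n),\quad 2<p<\infty.
\end{equation}

\subsection{Proof of Theorem~\ref{main1}}

We dilate each $m_i$ to a matrix symbol of the form $P+S$. The following lemma provides the entries.

\begin{lemma}\label{bary}
There are $\sigma_1,\cdots,\sigma_d$ in the open unit disc, depending only on $K$, with the following property. If $m$ satisfies \eqref{HM} and \eqref{St}, there are real sequences $\xi_0(k)$ and $\xi_{ll'}(k)$, for $k\ge1$ and $1\le l,l'\le d$, satisfying \eqref{M1} and
$$\xi_0^2+\sum_{l,l'}\xi_{ll'}^2=1,\qquad m(k)=\xi_0^2+\sum_{l,l'}\xi_{ll'}^2\,\sigma_l,\qquad m(-k)=\xi_0^2+\sum_{l,l'}\xi_{ll'}^2\,\sigma_{l'}.$$
\end{lemma}

\begin{proof}
Let $w(k)=(w_+(k),w_-(k))=(1-m(k),1-m(-k))$, and let $|w|$ denote the maximum norm. By \eqref{St} we have $|w|\le2$ and ${\rm Re}\,w_\pm\ge|w|/K$.

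We first show that
\begin{equation}\label{Gl}
|w(k+1)-w(k)|\les\frac{|w(k)|^{1/2}}k+\frac1{k^2}.
\end{equation}
We may assume $k\ge8$. For $1\le h\le k/2$, \eqref{HM} gives
$$|w(k+h)|\le K\,{\rm Re}\big(w_+(k+h)+w_+(k-h)\big)\les|w(k)|+h^2/k^2.$$
It also gives $w(k+h)-w(k)=h(w(k+1)-w(k))+O(h^2/k^2)$. Hence
$$h\,|w(k+1)-w(k)|\les|w(k)|+h^2/k^2,$$
and the choice $h=1\vee\lceil k|w(k)|^{1/2}/4\rceil$ yields \eqref{Gl}.

For $w\ne0$ put
$$\theta=\frac\pi2\min\big(1,\sqrt{K|w|}\,\big),\qquad\rho=\sin^2\theta,\qquad s_\pm=1-\frac{w_\pm}\rho.$$
If $K|w|\le1$, then $\rho=C|w|$ with $K\le C\le3K$, and
$$|s_\pm|^2\le1-\frac2{CK}+\frac1{C^2}\le1-\frac1{3K^2}.$$
If $K|w|\ge1$, then $s_\pm=m(\pm k)$ has modulus at most $1-K^{-2}$. So $s_\pm$ always lies in a closed disc $\Delta$ of radius less than $1$ that depends only on $K$.

Choose a convex polygon containing $\Delta$ in its interior, with vertices $\sigma_1,\cdots,\sigma_d$ in the open unit disc. By a partition of unity there are smooth strictly positive functions $\beta_l$ near $\Delta$ with $\sum_l\beta_l(s)=1$ and $\sum_l\beta_l(s)\sigma_l=s$. Put
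$$\xi_0=\cos\theta,\qquad\xi_{ll'}=\sin\theta\,\sqrt{\beta_l(s_+)\beta_{l'}(s_-)},$$
with $\xi_0=1$ and $\xi_{ll'}=0$ when $w=0$. The three identities follow from $1-\rho+\rho s_\pm=m(\pm k)$.

It remains to check \eqref{M1}. The function $\rho$ is Lipschitz in $w$ and comparable to $|w|$. So for two values $w,w'$ with $0<|w'|\le|w|$,
$$|\theta-\theta'|\les\frac{|w-w'|}{|w|^{1/2}},\qquad|s_\pm-s_\pm'|\les\frac{|w-w'|}{|w|}.$$
Hence each of the functions $\xi$ satisfies $|\xi(w)-\xi(w')|\les|w-w'|/|w|^{1/2}$, and this also holds for $w'=0$. Take $\{w,w'\}=\{w(k),w(k+1)\}$. If $|w|^{1/2}\ge1/k$, the bound is $O(1/k)$ by \eqref{Gl}. Otherwise it is at most $2|w|^{1/2}\le2/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Equip $\C^{d^2+2}$ with the uniform state, and choose an orthonormal basis $1,e_0,(e_{ll'})$ of its $L_2$-space consisting of real vectors. Let $\A_i=L_\infty(\T)\ot\C^{d^2+2}$. Apply Lemma~\ref{bary} to $m_i$, and for $k\ge1$ put
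$$\eta=\xi_0e_0+\sum_{l,l'}\xi_{ll'}e_{ll'},\qquad U={\rm Id}-|1-\eta\ra\la1-\eta|,\qquad f_{ll'}=Ue_{ll'}.$$
As $\eta$ is a unit vector orthogonal to $1$, the matrix $U$ is the reflection exchanging $1$ and $\eta$. So the $f_{ll'}(k)$ are real and orthonormal, and $\la f_{ll'},1\ra=\xi_{ll'}$. Define matrix symbols by $Q_i(0)=S_i(0)=0$ and
\begin{gather*}
Q_i(\pm k)=\sum_{l,l'}|f_{ll'}\ra\la f_{ll'}|,\\
S_i(k)=\sum_{l,l'}\sigma_l\,|f_{ll'}\ra\la f_{ll'}|,\qquad S_i(-k)=\sum_{l,l'}\sigma_{l'}\,|f_{ll'}\ra\la f_{ll'}|.
\end{gather*}
They define operators on $L_2(\A_i)$, denoted by the same letters. The symbol $Q_i$ is real and even, so $P_i={\rm Id}-Q_i$ is a real projection. Also $S_i=Q_iS_iQ_i$ has $L_2$-norm at most $\max_l|\sigma_l|<1$.

All entries of these symbols satisfy \eqref{M1}, so the $S_i$ are uniformly completely bounded on each $L_p$. Each coordinate of $({\rm Id}\ot Q_i)u$ is a finite sum of multipliers satisfying \eqref{M1} applied to bounded functions, so its BMO norm is $\les\|u\|_\infty$. Its $L_2$-norm is at most $\|({\rm Id}\ot Q_i)u\|_2$. As in \eqref{EM}, condition {\bf(E)} follows.

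By Theorem~\ref{main2}, $*_i(P_i+S_i)$ is completely bounded on $L_p(\A)$. By Lemma~\ref{bary}, the $(1,1)$ entry of $(P_i+S_i)(k)$ is $m_i(k)$ for $k\ne0$. So the multiplier of the theorem is the restriction of $*_i(P_i+S_i)$ to $\wh\F_\infty=*_iL_\infty(\T)$, followed by the conditional expectation onto this subalgebra.
\end{proof}

\subsection{Proof of Corollary~\ref{cubes}}

For i), let $Q_i$ be the multiplier on $\T$ with symbol $1_{|k|>N_i}$. Then $Q_iu=f_++f_-$, where $f_\pm$ are the parts with frequencies above $N_i$ and below $-N_i$. After multiplication by a character, each $f_\pm$ is a Riesz projection of a function with the same $L_\infty$-norm as $u$. Since $\|f_\pm\|_2\le\|Q_iu\|_2$, \eqref{EM} gives {\bf(E)} uniformly in $N_i$. Apply Theorem~\ref{main2} with $S_i=0$. The convergence follows from the density of $\C[\F_\infty]$.

For ii), let $m(k)=e^{-a}$ with $a=\zeta|k|^q$. The left side of \eqref{HM} is $\les\sup(|a|+|a|^2)e^{-|a|\cos\varphi}$, and
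$$|1-e^{-a}|\les\min(1,|a|)\les1-|e^{-a}|.$$
So Theorem~\ref{main1} applies with $K$ depending only on $q$ and $\varphi$. \qed

\appendix
\section{Necessity of the endpoint condition}

\subsection{Proof of the equivalence in Theorem~\ref{main3}}

If $(P_i)$ satisfies {\bf(E)}, so does $(\wt P_i)$, and Theorem~\ref{main2} applies. Conversely, assume that $\wt P$ has cb-norm $\kappa$ on $L_p$ for one $p>2$. We prove the inequality in {\bf(E)} for this $p$. That inequality is unchanged when the trace is rescaled, so we use normalized traces on matrices.

Let $u\in\M_n(\A_i)$ be a contraction and let $\varepsilon=(1,-1)\in\C^2$. The matrix
$$V=\begin{pmatrix}u&\varepsilon(1-uu^*)^{1/2}\\ \varepsilon(1-u^*u)^{1/2}&-u^*\end{pmatrix}\in\M_{2n}(\wt\A_i)$$
is unitary, and
$$b=V-\wt P_iV={\rm diag}\big(Q_iu,\,-(Q_iu)^*\big).$$
Put $\delta=\|b\|_2^2=\tau(V^*b)$. We may assume $\delta>0$, and we must show that $\|b\|_p\les\kappa\,\delta^{1/p}$.

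Let $N=\lfloor1/\delta\rfloor$, and let $w_1,\cdots,w_N$ be independent Haar distributed unitaries in $\M_{2n}$. Place $V$ and $b$ in the $j$-th copy of $\wt\A_i$, conjugate them by $w_j$, and call the results $V_j$ and $b_j$. Put $g_j=V_j-b_j$ and
$$x_j=V_j\cdots V_1,\qquad y_j=g_j\cdots g_1=\wt Px_j,$$
with $x_0=y_0=1$. Each $x_j$ is unitary, so $\|y_j\|_p\le\kappa$, where the norm includes integration over the $w_j$.

Let $\E$ be the conditional expectation onto the constant matrices. Averaging over $w_j$ gives $\E(V_j^*b_j)=\delta$ and $\E(g_jV_j^*)=1-\delta$. By freeness and independence, $\E(y_jx_j^*)=(1-\delta)^j$, and
$$d_j=x_{j-1}^*(V_j^*b_j-\delta)y_{j-1}$$
are martingale differences for the filtration generated by the matrices, $w_1,\cdots,w_j$ and the first $j$ copies. Telescoping gives
$$\sum_{j=1}^Nd_j=1-x_N^*y_N-\delta\sum_{j=1}^Nx_{j-1}^*y_{j-1},$$
so $\|\sum_jd_j\|_p\le1+2\kappa$.

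On the other hand, multiply $d_j$ by $x_{j-1}$ on the left and by $x_{j-1}^*$ on the right. Then take the conditional expectation onto the algebra generated by the matrices, $w_j$ and the $j$-th copy. This yields
$$\|d_j\|_p\ge(1-\delta)^{j-1}\|V^*b-\delta\|_p\ge\tfrac13\|V^*b-\delta\|_p,\qquad j\le N.$$
By interpolation between $p=2$ and $p=\infty$, we have $(\sum_j\|d_j\|_p^p)^{1/p}\le2\|\sum_jd_j\|_p$. Since $N\ge1/(2\delta)$ and $\kappa\ge1$, we conclude that
$$\|b\|_p\le\|V^*b-\delta\|_p+\delta\les\kappa\,\delta^{1/p}.\qquad\qed$$

\subsection{Uniform $L_p$-bounds are not sufficient}

For $\eta=2^{-i}$, $i\ge1$, choose a real centered function $f\in L_\infty[0,1]$ with $\|f\|_2=1$ and
$$|f|=c\,\big(\eta^{-1/2}1_{[0,\eta]}+\eta^{1/2}\log(1/\eta)\big),$$
so that $c\simeq1$. Let $Q_i$ be the orthogonal projection onto $\C f$. For $2\le p<\infty$ with conjugate exponent $p'$, its cb-norm on $L_p$ and on $L_{p'}$ is
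$$\|f\|_p\|f\|_{p'}\les1+\eta^{1/p}\log(1/\eta)\les p.$$
So the $\wt P_i$ are uniformly completely bounded on each $L_p$, $1<p<\infty$. However, $u={\rm sgn}f$ satisfies $Q_iu=\|f\|_1f$, and for $p>2$,
$$\frac{\|Q_iu\|_p^p}{\|Q_iu\|_2^2}=\|f\|_1^{p-2}\|f\|_p^p\gtrsim\log^{p-2}(1/\eta)\longrightarrow\infty.$$
By the previous subsection, $\wt P$ is not completely bounded on any $L_p$ with $p>2$. By duality the same holds for $1<p<2$. This completes the proof of Theorem~\ref{main3}. \qed

\end{document}
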